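\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Partial regularity]{Partial regularity and its failure for uniformly elliptic Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether viscosity solutions of uniformly elliptic Isaacs equations must be classical on some open set. If the first player has finitely many controls, we prove that every solution is $C^{2,\alpha}$ on an open dense set. If both players do and the diffusion matrices are constant, the singular set has measure zero for generic running costs. Without finiteness there is no partial regularity at all: in dimension five every closed set is the singular set of a solution, and some solutions are nowhere $C^2$.
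\end{abstract}
\maketitle

\section{Introduction}

We study the singular set of viscosity solutions of the Isaacs equation
\begin{equation}\label{eq:isaacs}
\inf_{i\in I}\,\sup_{j\in J}\big\{\tr(a_{ij}(x)D^2u)-f_{ij}(x)\big\}=0\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\rr^n$ is open. The singular set $\Sing(u)$ consists of the points that have no neighborhood in which $u$ is $C^2$. It is closed in $\Omega$. We prove that it is nowhere dense when $I$ is finite, and that it can be all of $\Omega$ when $I$ is infinite. Our assumptions are:
\begin{enumerate}[({A}1)]
\item there are $0<\lambda\le\Lambda$ such that the symmetric matrices $a_{ij}(x)$ have eigenvalues in $[\lambda,\Lambda]$;
\item for some $\gamma\in(0,1)$, the functions $a_{ij}$ and $f_{ij}$ are bounded in $C^{0,\gamma}(\Omega)$, uniformly in $i$ and $j$.
\end{enumerate}

Our first result is a special case of Theorem \ref{thm:dense full}, which also covers every semialgebraic operator $F(D^2u)$.

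\begin{thm}\label{thm:dense}
Assume (A1), (A2) and that $I$ is finite. There is $\alpha>0$, depending only on $n,\lambda,\Lambda,\gamma$, such that every viscosity solution $u$ of \eqref{eq:isaacs} is locally $C^{2,\alpha}$ on an open dense subset of $\Omega$. If $J$ is finite too, then on an open dense set $u$ locally solves one of the linear equations $\tr(a_{ij}D^2u)=f_{ij}$.
\end{thm}

For generic data we can replace density by full measure. The genericity condition is explicit, and is given in Section \ref{sec:ae}.

\begin{thm}\label{thm:ae}
Assume that $I$ and $J$ are finite, that the $a_{ij}$ are constant and positive definite, and that $f_{ij}\in C^2(\Omega)$. For almost every $t\in\rr^{I\times J}$, every viscosity solution $u$ of \eqref{eq:isaacs} with running costs $f_{ij}+t_{ij}|x|^2$ satisfies $|\Sing(u)|=0$.
\end{thm}

Some restriction on the controls is necessary. We prove:

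\begin{thm}\label{thm:closed}
Let $K$ be any relatively closed subset of $B_1\subset\rr^5$. There is an equation \eqref{eq:isaacs} with constant coefficients, satisfying (A1) and (A2), and a viscosity solution $u\in C^{1,1}(B_1)$ with $\Sing(u)=K$. The constants $\lambda,\Lambda$ do not depend on $K$. In particular, in every dimension $n\ge5$ there is a solution that is not $C^2$ on any nonempty open set.
\end{thm}

Finally, Theorem \ref{thm:dense} cannot be improved to everywhere regularity.

\begin{thm}\label{thm:finite}
There is an equation \eqref{eq:isaacs} in $\rr^5$ with constant coefficients and finite $I$ and $J$, satisfying (A1), that has a viscosity solution $u$ with $\Sing(u)=\{0\}$.
\end{thm}

The positive results rest on an idea that Caffarelli and Souganidis \cite{CS} and Turanova \cite[Section 5]{Tur} used to prove error estimates. The Alexandroff--Bakelman--Pucci (ABP) estimate bounds the measure of a contact set from below. The contact set therefore meets any set whose complement is small, and whatever is known on that set can be passed to the test function. In \cite{CS,Tur} the large set is the one where the solution has a controlled second-order expansion. We take instead the set where the solution satisfies \emph{a second, simpler equation}.

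The main difficulty is that the blow-up of an Isaacs operator at a corner is again an Isaacs operator, so a flat solution need not be close to a solution of any equation with a good regularity theory. We do not blow up the operator. We use the Baire category theorem, on the closure of the graph of $D^2u$, to find a point near which the small oscillations of $D^2u$ obey a single convex equation. The contact argument then transfers that equation to the blow-ups of $u$.

The negative results reverse the other ingredient of \cite{CS,Tur}, which is that the derivatives of a solution satisfy the Pucci inequalities. A function whose Hessian differences are uniformly indefinite solves some uniformly elliptic equation; this criterion is due to Nadirashvili and Vl\u{a}du\c{t} \cite{NV07,NV08}. We show that a singularity can be inserted at any smooth point of a suitable function of this kind without increasing the ellipticity ratio.

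Solutions of convex equations are $C^{2,\alpha}$ by the Evans--Krylov theorem. Cabr\'e and Caffarelli \cite{CaC} extended this to the minimum of a convex and a concave operator, which includes Isaacs equations with three operators. Nonclassical solutions were found in \cite{NV07,NV08}, and in dimension five by Nadirashvili, Tkachev and Vl\u{a}du\c{t} \cite{NTV}, whose cubic we use. Armstrong, Silvestre and Smart \cite{ASS} combined the estimate of \cite{CS} with Savin's theorem \cite{Sav} to show that the singular set has dimension at most $n-\varepsilon$ when the operator is $C^1$.

Two recent papers on nondifferentiable operators are the closest to ours. Guti\'errez and Huang \cite{GH} prove that the singular set has measure zero if the operator has a convex or concave tangent at every matrix, with a locally uniform modulus. Their criterion for finite control sets asks that all the switching hyperplanes be parallel. Theorems \ref{thm:dense} and \ref{thm:ae} need no condition on the corners of the operator. Chu \cite{Chu} constructs $C^{1,1}$ solutions in dimension five whose singular set is the union of a prescribed compact nowhere dense set and a countable set. The singular set can thus have positive measure, but these solutions are still classical on a dense set. To our knowledge, Theorem \ref{thm:closed} gives the first nowhere classical solution, and Theorem \ref{thm:finite} the first singular solution with finitely many controls.

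We do not decide whether the genericity condition in Theorem \ref{thm:ae} can be dropped, and our examples do not cover dimensions three and four.

The paper is organized as follows. Section \ref{sec:prelim} fixes notation and records the results that we quote. In Section \ref{sec:reg} we prove the contact lemma and a local regularity criterion. Theorems \ref{thm:dense} and \ref{thm:ae} are proved in Sections \ref{sec:dense} and \ref{sec:ae}. The examples are in Sections \ref{sec:closed} and \ref{sec:finite}. Both rely on an eigenvalue computation, which is carried out in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\Sym$ for the symmetric $n\times n$ matrices, with the operator norm $\|X\|$ and the inner product $\tr(XY)$. The largest eigenvalue of $X$ is $\lmax(X)$. The Pucci operators $\MM^+(X)$ and $\MM^-(X)$ are the maximum and minimum of $\tr(aX)$ over all $a\in\Sym$ with eigenvalues in $[\lambda,\Lambda]$. A function is \emph{twice differentiable} at a point if it has a second-order Taylor expansion there. We denote by $\mathcal D(u)$ the set of such points.

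\subsection{Viscosity solutions}
We consider operators $F:\Sym\times\Omega\to\rr$ such that:
\begin{enumerate}[({F}1)]
\item $\MM^-(X-Y)\le F(X,x)-F(Y,x)\le\MM^+(X-Y)$;
\item for each $R$ there is $C_R$ with $|F(X,x)-F(X,y)|\le C_R|x-y|^\gamma$ whenever $\|X\|\le R$.
\end{enumerate}
The operator in \eqref{eq:isaacs} has both properties. A continuous $u$ satisfies $F(D^2u,x)\ge0$ (resp. $\le0$) in the viscosity sense if $F(D^2\phi(x),x)\ge0$ (resp. $\le0$) whenever $\phi\in C^2$ and $u-\phi$ has a local maximum (resp. minimum) at $x$. A \emph{solution} satisfies both inequalities. Viscosity inequalities hold pointwise on $\mathcal D(u)$.

\begin{defn}
An operator $G$ is \emph{regular} if it satisfies (F1) and (F2), possibly with its own constants, and one of the following holds: $G$ is convex in $X$; $G$ is concave in $X$; $D_XG$ exists and is continuous on $\Sym\times\Omega$.
\end{defn}

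\subsection{Known results}
The first statement is \cite[Theorem 3.2]{CC} with a constant right-hand side.

\begin{prop}\label{prop:ABP}
Suppose that $w\in C(\overline B_\rho)$ satisfies $\MM^+(D^2w)\ge-L$ in $B_\rho$, with $L>0$, and that $m=\max_{\overline B_\rho}w-\max_{\partial B_\rho}w>0$. Then $w$ is touched from above by an affine function at every point of a subset of $B_\rho$ of measure at least $c\,(m/L\rho)^n$, where $c=c(n,\lambda,\Lambda)>0$.
\end{prop}

\begin{prop}\label{prop:known}
\begin{enumerate}
\item A uniformly bounded family of functions that satisfy
\begin{equation}\label{eq:pucci}
\MM^+(D^2v)\ge-L,\qquad \MM^-(D^2v)\le L\qquad\text{in }B_1
\end{equation}
is locally equicontinuous \cite[Proposition 4.10]{CC}.
\item If $F$ satisfies (F1) and (F2), every solution of $F(D^2u,x)=0$ is twice differentiable almost everywhere \cite{Tr,CCKS}.
\item If $G=G(X)$ is convex or concave and satisfies (F1), and $G(D^2v)=0$ in $B_1$, then $\|v\|_{C^{2,\alpha_0}(B_{1/2})}\le C(\sup|v|+|G(0)|)$, with $\alpha_0\in(0,1)$ and $C$ depending only on $n,\lambda,\Lambda$ \cite[Theorem 6.6]{CC}.
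\end{enumerate}
\end{prop}

\section{The regularity criterion}\label{sec:reg}

In this section we show that $u$ is classical near a point of $\mathcal D(u)$ if its Hessian satisfies a regular equation whenever it is close to its value at that point. No relation between the two operators is assumed.

\begin{prop}\label{prop:criterion}
Assume (F1), (F2), and let $u$ solve $F(D^2u,x)=0$ in $\Omega$. Let $x_0\in\mathcal D(u)$ and $M_0=D^2u(x_0)$. Suppose that there are a regular operator $G$ and $r_0>0$ such that
\begin{equation}\label{eq:hyp}
G(D^2u(x),x)=0\quad\text{whenever }x\in\mathcal D(u),\ |x-x_0|<r_0,\ \|D^2u(x)-M_0\|<r_0 .
\end{equation}
Then $u$ is $C^{2,\alpha}$ and solves $G(D^2u,x)=0$ in a neighborhood of $x_0$. The exponent $\alpha$ depends only on $n$, the ellipticity constants of $G$, and the H\"older exponents of $F$ and $G$.
\end{prop}

We may assume that $F$ and $G$ have the same H\"older exponent $\gamma$. We fix $0<\alpha<\min\{\gamma,\alpha_0\}$, where $\alpha_0$ is the exponent of Proposition \ref{prop:known}(3) for the ellipticity constants of $G$. The proof uses two lemmas. The first is the contact argument of \cite{CS,Tur}, in a form suited to blow-ups.

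\begin{lem}\label{lem:contact}
Let $v_k\in C(B_1)$ be twice differentiable almost everywhere, satisfy \eqref{eq:pucci}, and converge locally uniformly to $v$. Let $E_k\subset B_1$ satisfy $|E_k|\to0$. Suppose that $\phi\in C^2$ and $v-\phi$ has a local maximum (resp. minimum) at $\bar y$. Then, along a subsequence, there are $y_k\in\mathcal D(v_k)\setminus E_k$ such that
\[
y_k\to\bar y,\qquad D^2v_k(y_k)\to Z,\qquad Z\le D^2\phi(\bar y)\quad(\text{resp. }Z\ge D^2\phi(\bar y)).
\]
\end{lem}

\begin{lem}\label{lem:flat}
Under the assumptions of Proposition \ref{prop:criterion} there are $\tau\in(0,1/2)$, $C_1$ and $\varepsilon_0>0$ with the following property. Suppose that $|z-x_0|\le\varepsilon_0$, $0<\varepsilon\le\varepsilon_0$, $r^\gamma\le\varepsilon_0\varepsilon$, and that $p$ is a quadratic polynomial with
\[
\|D^2p-M_0\|\le r_0/2,\qquad |u-p|\le\varepsilon r^2\text{ in }B_r(z).
\]
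Then there is a quadratic polynomial $p'$ with
\[
\|D^2p'-D^2p\|\le C_1\varepsilon,\qquad |u-p'|\le\tau^\alpha\varepsilon(\tau r)^2\text{ in }B_{\tau r}(z).
\]
\end{lem}

We first deduce the proposition from the lemmas.

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Fix $\varepsilon\le\varepsilon_0$ with $C_1\varepsilon/(1-\tau^\alpha)\le r_0/2$. Let $p_0$ be the second-order Taylor polynomial of $u$ at $x_0$. Choose $r\le\varepsilon_0$ so small that $r^\gamma\le\varepsilon_0\varepsilon$ and $|u-p_0|\le\varepsilon r^2$ in $B_{2r}(x_0)$.

For any $z\in B_r(x_0)$ we apply Lemma \ref{lem:flat} repeatedly, with radii $\tau^kr$ and flatness $\tau^{k\alpha}\varepsilon$. The condition on the radius persists because $\alpha<\gamma$. The Hessians stay within $r_0/2$ of $M_0$ by the choice of $\varepsilon$. We obtain quadratic polynomials $p_k$ with $|u-p_k|\le\varepsilon r^2\tau^{k(2+\alpha)}$ in $B_{\tau^kr}(z)$. These bounds are uniform in $z$, so $u\in C^{2,\alpha}(B_{r/2}(x_0))$. Now $D^2u$ is continuous, and \eqref{eq:hyp} gives the equation near $x_0$.
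\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:contact}]
We treat the case of a maximum. After adding $|y-\bar y|^4$ to $\phi$, we have $(v-\phi)(y)\le(v-\phi)(\bar y)-|y-\bar y|^4$ in some ball $\overline B_{\rho_0}(\bar y)$. In this ball $w_k=v_k-\phi$ satisfies $\MM^+(D^2w_k)\ge-L'$, where $L'=L+n\Lambda\sup\|D^2\phi\|$.

Fix $\rho\le\rho_0$. For large $k$, the maximum of $w_k$ over $\overline B_\rho(\bar y)$ exceeds its maximum over the boundary by at least $\rho^4/2$. By Proposition \ref{prop:ABP}, the measure of the contact set is bounded below independently of $k$. For large $k$ it therefore contains a point $y_k\in\mathcal D(v_k)\setminus E_k$. At this point $D^2w_k\le0$, and hence
\[
-L'\le\MM^+(D^2w_k(y_k))\le-\lambda\|D^2w_k(y_k)\|.
\]
So $D^2v_k(y_k)\le D^2\phi(y_k)$, and $D^2v_k(y_k)$ is bounded independently of $k$ and $\rho$. We conclude by letting $\rho\to0$ along a diagonal sequence.
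\end{proof}

\begin{rem}\label{rem:strong}
A $C^{1,1}$ function satisfies \eqref{eq:pucci} for some $L$. Applying Lemma \ref{lem:contact} to a constant sequence, we recover the known fact that a $C^{1,1}$ function that solves $F(D^2u)=0$ almost everywhere is a viscosity solution.
\end{rem}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
If $v\in C(B_1)$ and $|v|\le1$, then $v-3|y|^2$ has an interior maximum and $v+3|y|^2$ has an interior minimum. Suppose in addition that $G_\infty(D^2v)=0$, where $G_\infty$ is convex or concave with the ellipticity constants of $G$. Then $G_\infty(-6\,\mathrm{Id})\le0\le G_\infty(6\,\mathrm{Id})$, which bounds $|G_\infty(0)|$. By Proposition \ref{prop:known}(3) we can fix $C_1$ and $\tau$ so that the second-order Taylor polynomial $q$ at $0$ of every such $v$ satisfies
\begin{equation}\label{eq:q}
\|D^2q\|\le C_1,\qquad |v-q|\le\tfrac12\tau^{2+\alpha}\text{ in }B_\tau.
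\end{equation}

Suppose that no $\varepsilon_0$ works. Then the conclusion fails for some $z_k\to x_0$, $\varepsilon_k\to0$, $r_k$ and $p_k$ with $r_k^\gamma/\varepsilon_k\to0$. Set $M_k=D^2p_k$ and
\[
v_k(y)=\frac{(u-p_k)(z_k+r_ky)}{\varepsilon_kr_k^2},\qquad G_k(X)=\frac{G(M_k+\varepsilon_kX,z_k)}{\varepsilon_k}.
\]
We have $|v_k|\le1$ in $B_1$. Testing with $\pm3|y|^2$ gives points $x',x''\in B_{r_k}(z_k)$ with
\[
F(M_k-6\varepsilon_k\mathrm{Id},x'')\le0\le F(M_k+6\varepsilon_k\mathrm{Id},x').
\]
By (F1) and (F2), $|F(M_k,\cdot)|\le L\varepsilon_k$ in $B_{r_k}(z_k)$, with $L$ independent of $k$. Thus $v_k$ satisfies \eqref{eq:pucci}, and a subsequence converges locally uniformly to some $v$.

Suppose that $y_k\in\mathcal D(v_k)$ and that $D^2v_k(y_k)$ is bounded. For large $k$ the point $z_k+r_ky_k$ satisfies the conditions in \eqref{eq:hyp}. By (F2) for $G$,
\begin{equation}\label{eq:Gk}
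G_k(D^2v_k(y_k))=O(r_k^\gamma/\varepsilon_k)\to0 .
\end{equation}
Lemma \ref{lem:contact} with $\phi=3|y|^2$ supplies such points along a subsequence, so $G_k(0)$ is bounded along it. Passing to a further subsequence, $G_k$ converges locally uniformly to an operator $G_\infty$ with the ellipticity constants of $G$. This operator is convex, concave or affine, according to the type of $G$.

If $v-\phi$ has a local maximum at $\bar y$, then Lemma \ref{lem:contact} and \eqref{eq:Gk} give $Z\le D^2\phi(\bar y)$ with $G_\infty(Z)=0$. Hence $G_\infty(D^2\phi(\bar y))\ge0$. Minima are handled in the same way, so $G_\infty(D^2v)=0$. With $q$ as in \eqref{eq:q}, the polynomial $p_k+\varepsilon_kr_k^2\,q((\cdot-z_k)/r_k)$ satisfies the conclusion for large $k$. This is a contradiction.
\end{proof}

\section{Regularity on a dense set}\label{sec:dense}

We now state and prove the general form of Theorem \ref{thm:dense}.

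\begin{thm}\label{thm:dense full}
Assume (F1), (F2), and that there are countably many regular operators $G_k$ with
\begin{equation}\label{eq:cover}
\{F=0\}\subset\bigcup_k\{G_k=0\}\quad\text{in }\Sym\times\Omega .
\end{equation}
Let $u$ solve $F(D^2u,x)=0$ in $\Omega$. Then every ball in $\Omega$ contains a smaller ball in which, for some $k$ and some $\alpha>0$, the function $u$ is a $C^{2,\alpha}$ solution of $G_k(D^2u,x)=0$.
\end{thm}

\begin{proof}
Let $B\subset\Omega$ be an open ball and set
\[
\Gamma=\{(D^2u(x),x):x\in B\cap\mathcal D(u)\}.
\]
This set is nonempty by Proposition \ref{prop:known}(2). Its closure $\overline\Gamma$ in $\Sym\times B$ is locally compact and lies in $\{F=0\}$. By \eqref{eq:cover} and the Baire category theorem, one of the closed sets $\overline\Gamma\cap\{G_k=0\}$ has nonempty interior relative to $\overline\Gamma$. Since $\Gamma$ is dense in $\overline\Gamma$, this interior contains a point $(D^2u(x_0),x_0)$ of $\Gamma$. Thus \eqref{eq:hyp} holds at $x_0$ with $G=G_k$, and Proposition \ref{prop:criterion} applies.
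\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
If $I$ is finite, the infimum in \eqref{eq:isaacs} is attained. So \eqref{eq:cover} holds with the convex operators $\sup_j\{\tr(a_{ij}(x)X)-f_{ij}(x)\}$, $i\in I$. They share the constants $\lambda,\Lambda,\gamma$, so $\alpha$ is uniform. If $J$ is finite too, \eqref{eq:cover} holds with the linear operators themselves.
\end{proof}

\begin{cor}\label{cor:semialg}
Let $F=F(X)$ satisfy (F1), and suppose that $\{F=0\}$ is a countable union of $C^1$ submanifolds of $\Sym$, of any dimensions. Then the singular set of every solution of $F(D^2u)=0$ is nowhere dense. This holds in particular if $F$ is semialgebraic.
\end{cor}

\begin{proof}
Let $M$ be a point of one of the submanifolds, and let $T$ be the tangent space there. By (F1), $\MM^-\le0\le\MM^+$ on $T$, so $T$ contains no nonzero semidefinite matrix. By separation there is a positive definite $a$ orthogonal to $T$.

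Near $M$ the submanifold is a graph over $T$. It therefore lies, near $M$, in the zero set of
\[
G(X)=\tr(a(X-M))-h(\pi_T(X-M)),
\]
where $\pi_T$ is the orthogonal projection and $h$ is $C^1$ with $h(0)=0$ and $Dh(0)=0$. After cutting off $h$ near $0$ we may assume that $Dh$ is small everywhere, and then $G$ is regular. Countably many such operators give \eqref{eq:cover}. Finally, a semialgebraic set is a finite union of smooth submanifolds \cite[Section 2.9]{BCR}.
\end{proof}

\section{Regularity almost everywhere}\label{sec:ae}

Here we give the precise form of Theorem \ref{thm:ae}. We list the pairs $(a_{ij},f_{ij})$ as $(a_1,f_1),\dots,(a_m,f_m)$ and write $L_k=\tr(a_kD^2)$.

\begin{thm}\label{thm:ae full}
Assume that $I$ and $J$ are finite, that the $a_k$ are constant and positive definite, and that $f_k\in C^2(\Omega)$. Assume that for all $k\ne l$,
\begin{equation}\label{eq:generic}
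L_kf_l\ne L_lf_k\quad\text{almost everywhere in }\Omega.
\end{equation}
Then every solution $u$ of \eqref{eq:isaacs} satisfies $|\Sing(u)|=0$.
\end{thm}

Theorem \ref{thm:ae} follows. Indeed, adding $t_k|x|^2$ to each $f_k$ changes $L_kf_l-L_lf_k$ by the constant $2(t_l\tr a_k-t_k\tr a_l)$. At most countably many level sets of a function have positive measure, so \eqref{eq:generic} holds for all $t$ outside countably many hyperplanes.

\subsection{Outline}
Where only one control pair is active, Proposition \ref{prop:criterion} applies. If two pairs were active on an open set, we could differentiate $L_ku=f_k$ and $L_lu=f_l$ and contradict \eqref{eq:generic}. On a set that merely has positive measure we cannot differentiate. We blow up at a density point instead, and Lemma \ref{lem:contact} shows that the limit solves both equations everywhere.

\subsection{Proof of Theorem \ref{thm:ae full}}
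The statement is local, so we may assume (A2). Let $F$ be the operator in \eqref{eq:isaacs}. For $x\in\mathcal D(u)$ set $\Theta(x)=\{k:L_ku(x)=f_k(x)\}$, which is nonempty. The operator $F$ is continuous and at each point equals one of the functions $\tr(a_kX)-f_k(x)$. Hence, for $x_0\in\mathcal D(u)$ and $(X,x)$ near $(D^2u(x_0),x_0)$,
\begin{equation}\label{eq:active}
F(X,x)\in\{\tr(a_kX)-f_k(x):k\in\Theta(x_0)\}.
\end{equation}
If $\Theta(x_0)$ has one element, \eqref{eq:active} gives \eqref{eq:hyp} with a linear $G$, and so $x_0\notin\Sing(u)$. It remains to show that $E=\{x\in\mathcal D(u):\Theta(x)=\Theta\}$ is a null set whenever $\Theta$ has at least two elements.

Suppose that it is not. After relabeling and translating, we have $1,2\in\Theta$, the origin belongs to $E$ and is a density point of $E$, and $L_1f_2(0)\ne L_2f_1(0)$. Define
\[
e(r)=\inf_p\,\max\Big\{r^{-2}\sup_{B_r}|u-p|,\ \max_{k\in\Theta}\sup_{B_r}|f_k-L_kp|\Big\},
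\]
where $p$ ranges over the polynomials of degree at most four. Taking for $p$ the second-order Taylor polynomial $p_0$ of $u$ at $0$, we see that $e(r)\to0$ as $r\to0$.

We claim that, for some $c>0$ and all small $r$,
\begin{equation}\label{eq:lower}
e(r)\ge cr^2 .
\end{equation}
Let $\tilde f_k$ be the second-order Taylor polynomial of $f_k$ at $0$. For any $p$, the polynomials $h_k=\tilde f_k-L_kp$ are quadratic. Since $L_1$ and $L_2$ commute, $L_1h_2-L_2h_1$ equals the nonzero constant $(L_1f_2-L_2f_1)(0)$. So one of $h_1,h_2$ has supremum norm at least $2cr^2$ on $B_r$, with $c$ independent of $p$. As $f_k-\tilde f_k=o(r^2)$, this proves \eqref{eq:lower}.

Next we claim that there is $\tau\in(0,1/2)$ such that, for all small $r$,
\begin{equation}\label{eq:decay}
e(\tau r)\le\tau^{5/2}e(r).
\end{equation}
Iterating \eqref{eq:decay} contradicts \eqref{eq:lower}, so this will finish the proof.

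Suppose that \eqref{eq:decay} fails along a sequence $r_s\to0$, for a value of $\tau$ fixed below. Set $e_s=2e(r_s)$, and choose $p_s$ for which the maximum in the definition of $e(r_s)$ is at most $e_s$. Define
\[
v_s(y)=\frac{(u-p_s)(r_sy)}{e_sr_s^2},\qquad g_{k,s}(y)=\frac{(f_k-L_kp_s)(r_sy)}{e_s}\quad(k\in\Theta).
\]
These functions are bounded by $1$ in $B_1$. By \eqref{eq:lower}, $g_{k,s}$ differs from a quadratic polynomial by $o(1)$. Along a subsequence it converges uniformly to a quadratic polynomial $g_k$.

We have $\sup_{B_{r_s}}|p_s-p_0|=o(r_s^2)$, and the degrees are bounded. Hence $D^2p_s-D^2u(0)\to0$ uniformly on $B_{r_s}$. By \eqref{eq:active}, $|F(D^2p_s(x),x)|\le e_s$ in $B_{r_s}$. Thus $v_s$ satisfies \eqref{eq:pucci} with $L=1$, and a subsequence converges locally uniformly to some $v$.

The sets $E_s=B_1\setminus r_s^{-1}E$ have measure tending to zero, and outside them $L_kv_s=g_{k,s}$ for all $k\in\Theta$. By Lemma \ref{lem:contact}, $v$ is a viscosity solution of $L_kv=g_k$ in $B_1$ for every $k\in\Theta$. So $v$ is smooth, and its fourth-order Taylor polynomial $q$ at $0$ satisfies
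\[
|v-q|\le C\tau^5\text{ in }B_\tau,\qquad L_kq=g_k\quad(k\in\Theta),
\]
where $C$ depends only on $n,\lambda,\Lambda$. Using $p_s+e_sr_s^2q(\cdot/r_s)$ in the definition of $e(\tau r_s)$, we find
\[
e(\tau r_s)\le2e(r_s)\big(C\tau^3+o(1)\big).
\]
If $\tau$ was chosen with $4C\tau^{1/2}\le1$, this gives \eqref{eq:decay} for large $s$, a contradiction. \qed

\section{Solutions with a prescribed singular set}\label{sec:closed}

This section contains the proof of Theorem \ref{thm:closed}. We identify $\rr^5$ with the traceless symmetric $3\times3$ matrices, with $|x|^2=\tr(x^2)$, and use the Cartan cubic
\[
P(x)=\tfrac{\sqrt6}{3}\tr(x^3).
\]
For $\delta\in[0,1]$ and $x\neq0$ let $H_\delta(x)=|x|^\delta D^2(|x|^{-\delta}P)(x)$. Explicitly,
\begin{equation}\label{eq:H}
H_\delta(x)=D^2P-\delta\,\frac{x\otimes DP+DP\otimes x+P\,\mathrm{Id}}{|x|^2}+\delta(\delta+2)\frac{P\,x\otimes x}{|x|^4}.
\end{equation}
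With $H_\delta(0)=0$, this map is homogeneous of degree one and Lipschitz. The next proposition is proved in the appendix. For $\delta=1$ and unit vectors, the indefiniteness that it expresses is due to \cite{NTV}.

\begin{prop}\label{prop:cartan}
There is $c_0>0$ such that $\lmax(H_\delta(x)-H_\delta(y))\ge c_0|x-y|$ for all $x,y\in\rr^5$ and all $\delta\in[0,1]$.
\end{prop}

Given a constant $\Lambda_*>1$, which is fixed in Lemma \ref{lem:core}, set
\[
N(Z)=\Lambda_*\lmax(Z)-\|Z\| .
\]
The function $N$ is positively homogeneous, with Lipschitz constant at most $\Lambda_*+1$.

\begin{defn}
A function $u\in C^{1,1}_{loc}(\rr^5)$ is \emph{admissible} if it is smooth outside a finite set and, for some $c>0$,
\begin{equation}\label{eq:adm}
N(D^2u(x)-D^2u(y))\ge c|x-y|
\end{equation}
for all $x,y$ outside that set. At a point where $u$ is smooth, the \emph{cubic of $u$} is the homogeneous part of degree three of its Taylor series. We denote by $\mathcal C$ the set of homogeneous cubic polynomials $p$ with $N(D^2p(e))>0$ for all $e\ne0$.
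\end{defn}

The set $\mathcal C$ is open. Letting $y\to x$ in \eqref{eq:adm} shows that all cubics of an admissible function belong to $\mathcal C$.

\subsection{Outline}
We build one admissible function that is singular at the origin and equals $P$ outside the unit ball. A small copy of it can be glued in wherever the cubic is $P$. At any other smooth point we first deform the cubic into $P$, slowly on a logarithmic scale. Each such operation may decrease the constant $c$ in \eqref{eq:adm}, but it does not change $\Lambda_*$. We can therefore repeat it at a dense sequence of points.

\subsection{Proof of Theorem \ref{thm:closed}}
We need three lemmas.

\begin{lem}\label{lem:core}
There are $\Lambda_*$ and an admissible function $U$, smooth outside the origin, such that $U=P$ outside $B_1$ and $D^2U$ has no limit at $0$.
\end{lem}

In particular $P$ is admissible. Let $\mathcal C_0$ be the connected component of $\mathcal C$ that contains $P$.

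\begin{lem}\label{lem:path}
For every $p\in\mathcal C_0$ there is a smooth admissible function that equals $p$ outside $B_1$ and equals $P$ near $0$.
\end{lem}

\begin{lem}\label{lem:glue}
Let $u$ be admissible and smooth near $x_0$, with cubic $p$ at $x_0$. Let $w$ be admissible and smooth outside the origin, with $w=p$ outside $B_1$. Then for all small $\rho>0$ the function
\[
u_\rho(x)=u(x)+\rho^3(w-p)\Big(\frac{x-x_0}{\rho}\Big)
\]
is admissible. Moreover $u_\rho-u$ is supported in $\overline B_\rho(x_0)$, and $\|D^2(u_\rho-u)\|_{L^\infty}\le C\rho$.
\end{lem}

The lemmas are proved after the theorem.

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $x_1,x_2,\dots$ be a finite or infinite sequence of distinct points that is dense in $K$. Starting from $u_0=P$, we construct admissible functions $u_k$ that equal $P$ outside a compact set and are smooth outside $\{x_1,\dots,x_k\}$.

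Suppose that $u_{k-1}$ is given. Its cubics lie in $\mathcal C$, depend continuously on the point in the connected set $\rr^5\setminus\{x_1,\dots,x_{k-1}\}$, and equal $P$ far away. Hence its cubic $p$ at $x_k$ lies in $\mathcal C_0$. We apply Lemma \ref{lem:glue} at $x_k$ with the function given by Lemma \ref{lem:path}. The result is smooth near $x_k$ and has cubic $P$ there. We apply Lemma \ref{lem:glue} again at $x_k$, with $w=U$, and call the result $u_k$. Then
\[
\omega_k=\limsup_{x,y\to x_k}\|D^2u_k(x)-D^2u_k(y)\|>0 .
\]
We take the two radii so small that $u_k-u_{k-1}$ is supported in $B_{2^{-k}}(x_k)$ and
\[
\|D^2(u_k-u_{k-1})\|_{L^\infty}\le2^{-k-2}\min\{1,\omega_1,\dots,\omega_{k-1}\}.
\]

The functions $u_k$ converge in $C^{1,1}_{loc}$ to a function $u$, and $\|D^2(u-u_k)\|_{L^\infty}\le\omega_k/4$. So $u$ is not $C^2$ near any $x_k$. Each point outside $\overline K$ has a neighborhood that meets only finitely many of the supports, and $u$ is smooth there. Thus, in $B_1$, we have $\Sing(u)=K$.

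Let $\mathcal Y$ be the closure of the set of matrices $\lim_kD^2u_k(x)$, where $x\in B_1\setminus\{x_1,x_2,\dots\}$. It is compact and contains $D^2u(x)$ for almost every $x\in B_1$. By \eqref{eq:adm}, $N(Y-Y')\ge0$ for all $Y,Y'\in\mathcal Y$. Take $\lambda=1$ and $\Lambda=4\Lambda_*$. If $N(Z)\ge0$, then $\MM^+(Z)\ge\Lambda\lmax(Z)-4\|Z\|\ge0$. Therefore the Isaacs operator
\[
F(X)=\min_{Y\in\mathcal Y}\MM^+(X-Y)=\min_{Y\in\mathcal Y}\ \max_{\mathrm{Id}\le a\le\Lambda\mathrm{Id}}\{\tr(aX)-\tr(aY)\}
\]
vanishes on $\mathcal Y$. By Remark \ref{rem:strong}, $u$ is a viscosity solution of $F(D^2u)=0$ in $B_1$.

For the last assertion take $K=B_1$. If $n>5$, regard $u$ as independent of the additional variables and add their Laplacian to $F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:core}]
Fix a smooth $\theta:\rr\to(0,1]$ with $\theta(t)=1$ for $t\le0$ and $\theta(t)=e^{-t}$ for $t\ge1$. Then $|\theta'|+|\theta''|\le C\theta$. For a small $\eta\in(0,1)$, write $r=|x|$ and $s=-\log r$, and set
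\[
\delta(s)=1-\theta(\eta s),\qquad g(r)=\exp\int_0^s\delta,\qquad U(x)=g(r)P(x),\qquad \xi(x)=g(r)x .
\]
We have $g\ge1$, with $g=1$ for $r\ge1$. The function $b(r)=rg(r)=|\xi|$ satisfies
\[
\frac{d\log b}{ds}=-\theta(\eta s),\qquad b'(r)=\theta(\eta s)g(r).
\]
Since $\theta$ is integrable at $+\infty$, $b$ has a positive limit $b_0$ as $r\to0$. For small $r$ we have $b'(r)\ge b_0r^{\eta-1}$, so $\inf b'>0$. Together with $b(r)\ge r$, this gives
\begin{equation}\label{eq:expand}
|\xi(x)-\xi(y)|\ge c|x-y|\qquad(x,y\neq0).
\end{equation}

Using $rg'=-\delta g$ and \eqref{eq:H}, we compute
\[
D^2U(x)=H_{\delta(s)}(\xi)+\delta'(s)\frac{P(\xi)\,\xi\otimes\xi}{|\xi|^4}.
\]
Thus $U\in C^{1,1}_{loc}$. Along the ray through a unit vector $e$, $D^2U$ tends to $b_0H_1(e)$ at the origin. By Proposition \ref{prop:cartan}, this limit depends on $e$.

We have $|\delta'|+|\delta''|\le C\eta\,\theta(\eta s)$. Hence $|\delta'|\le C\eta$, and both $\delta$ and $\delta'$ are $C\eta$-Lipschitz functions of $\log|\xi|$. Let $0<|y|\le|x|$, and write $\xi=\xi(x)$, $\zeta=\xi(y)$, and $\delta$ for the value at $x$. Since $|\zeta|\log(|\xi|/|\zeta|)\le|\xi-\zeta|$, we obtain
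\[
Z:=D^2U(x)-D^2U(y)=H_\delta(\xi)-H_\delta(\zeta)+O(\eta|\xi-\zeta|),
\]
where the implied constant is independent of $\eta$. We fix $\eta$ so small that Proposition \ref{prop:cartan} gives $\lmax(\pm Z)\ge\frac12c_0|\xi-\zeta|$. We also have $\|Z\|\le C_2|\xi-\zeta|$ for some $C_2\ge c_0$. With $\Lambda_*=4C_2/c_0$ we get $N(\pm Z)\ge C_2|\xi-\zeta|$, and \eqref{eq:adm} follows from \eqref{eq:expand}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:path}]
Since $\mathcal C_0$ is open and connected, it contains a smooth path $p_t$ with $p_t=p$ for $t\le0$ and $p_t=P$ for $t\ge1$. By compactness, $N(D^2p_t(e))\ge c|e|$ for all $t$ and $e$. Set $t(x)=-\eta\log|x|$ and $w(x)=p_{t(x)}(x)$, where $\eta\in(0,1)$. Then
\[
D^2w(x)=(D^2p_{t(x)})(x)+E(x),
\]
where $E$ is smooth and $|DE|\le C\eta$. If $0<|y|\le|x|$, then
\[
\|(D^2p_{t(y)})(y)-(D^2p_{t(x)})(y)\|\le C\eta|y|\log(|x|/|y|)\le C\eta|x-y| .
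\]
The Hessian of a homogeneous cubic is linear in the point, so
\[
D^2w(x)-D^2w(y)=(D^2p_{t(x)})(x-y)+O(\eta|x-y|).
\]
For small $\eta$ this yields \eqref{eq:adm}, for both orders of $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:glue}]
The last sentence of the lemma is clear. Let $c$ and $c'$ be the constants in \eqref{eq:adm} for $u$ and $w$. We check \eqref{eq:adm} for $u_\rho$ in three cases.

If neither point lies in $B_\rho(x_0)$, nothing has changed.

Suppose that one point lies in $B_\rho(x_0)$ and the other outside $B_{R\rho}(x_0)$. Then $|x-y|\ge(R-1)\rho$, while the difference of the Hessians has changed by at most $C\rho$. We fix $R$, independently of $\rho$, so large that \eqref{eq:adm} holds with $c/2$.

Finally, suppose that both points lie in $B_{R\rho}(x_0)$. In this ball,
\[
u_\rho=(\text{quadratic polynomial})+\rho^3w\big((\cdot-x_0)/\rho\big)+h,\qquad |D^3h|\le CR\rho .
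\]
The middle term satisfies \eqref{eq:adm} with the constant $c'$. So for small $\rho$, $u_\rho$ satisfies it with $c'/2$.
\end{proof}

\section{A singular solution with finitely many controls}\label{sec:finite}

We prove Theorem \ref{thm:finite} by perturbing the solution $P/|x|$ of \cite{NTV}, within the functions that are homogeneous of degree two, until its Hessian lies in a finite union of polytopes.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
For a function $\varphi$ on the unit sphere $S^4$, let $\mathbf H\varphi$ be the restriction to $S^4$ of the Hessian of $|x|^2\varphi(x/|x|)$. Then $\mathbf HP=H_1$. By Proposition \ref{prop:cartan}, $H_1$ embeds $S^4$ as a submanifold $\mathcal N$ of $\Sym$ whose tangent spaces contain no nonzero semidefinite matrix. So each normal space contains a positive definite matrix. A partition of unity gives a smooth positive definite normal field $a$ on $\mathcal N$.

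Let $\pi$ be the nearest point projection onto $\mathcal N$, defined in a tubular neighborhood. The function $G_0(X)=\tr\big(a(\pi X)(X-\pi X)\big)$ vanishes on $\mathcal N$ and has gradient $a$ there. The operator $L\varphi=\tr(a(H_1)\mathbf H\varphi)$ is elliptic on $S^4$, so it is Fredholm from $C^{2,1/2}$ to $C^{0,1/2}$. Choose a basis of smooth functions $\psi_1,\dots,\psi_m$ for a complement of its range. For $f\in C^{0,1/2}$, let $Tf$ be the unique pair $(\varphi,t)\in C^{2,1/2}\times\rr^m$ with
\[
L\varphi+\sum_kt_k\psi_k=f,\qquad\varphi\perp\ker L\text{ in }L^2 .
\]
The operator $T$ is bounded. Set $G^t=G_0+\sum_kt_k\,\psi_k\circ H_1^{-1}\circ\pi$.

Let $G^t_h$ be the piecewise affine interpolant of $G^t$ on the standard triangulation of $\Sym$ with mesh $h$. For $|t|\le1$, the supremum and the Lipschitz constant of $G^t_h-G^t$ are $O(h)$ in a fixed neighborhood of $\mathcal N$. Hence, for small $(\varphi,t)$,
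\[
G^t_h(H_1+\mathbf H\varphi)=L\varphi+\sum_kt_k\psi_k+Q(\varphi,t),\qquad
\|Q\|_{C^{0,1/2}}\le C\big(\|\varphi\|_{C^{2,1/2}}+|t|\big)^2+Ch .
\]
For a suitable $C'$ and small $h$, the map $(\varphi,t)\mapsto-TQ(\varphi,t)$ sends the closed ball of radius $C'h$ in $C^{2,1/2}\times\rr^m$ to itself. This ball is compact and convex in $C^2\times\rr^m$. The map is continuous in that topology, because $Q$ is continuous into $C^0$ and the problem defining $T$ has a unique solution. Schauder's fixed point theorem gives $(\varphi,t)$ with $G^t_h(H_1+\mathbf H\varphi)=0$.

Let $u(x)=|x|^2(P+\varphi)(x/|x|)$. This function is $C^{1,1}$, and it is $C^2$ outside the origin. Its Hessian is homogeneous of degree zero and, for small $h$, not constant. Thus $\Sing(u)=\{0\}$.

Let $\mathcal Y$ be the zero set of $G^t_h$ in the union of the closed simplices that meet the range of $D^2u$. It is a finite union of polytopes, contains the range of $D^2u$, and lies within $O(h)$ of $\mathcal N$. We claim that, for small $h$,
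\begin{equation}\label{eq:cone}
\lmax(Y-Y')\ge c\|Y-Y'\|\qquad\text{for all }Y,Y'\in\mathcal Y .
\end{equation}
There is $d>0$, independent of $h$, such that the gradients of $G^t_h$ are uniformly positive definite within distance $2d$ of $\mathcal N$. If $\|Y-Y'\|\le d$, integrating along the segment shows that $Y-Y'$ is orthogonal to a uniformly positive definite matrix, and \eqref{eq:cone} follows. If $\|Y-Y'\|>d$, then $Y-Y'$ is within $O(h)$ of a difference of values of $H_1$, and \eqref{eq:cone} follows from Proposition \ref{prop:cartan}.

By compactness there is a polytope $\mathcal A$ of positive definite matrices such that $\max_{a\in\mathcal A}\tr(aZ)\ge0$ whenever $\lmax(Z)\ge c\|Z\|$. By \eqref{eq:cone}, the operator
\[
F(X)=\min_{Y\in\mathcal Y}\max_{a\in\mathcal A}\tr(a(X-Y))
\]
vanishes on $\mathcal Y$. So $u$ solves $F(D^2u)=0$, by Remark \ref{rem:strong}.

It remains to write $F$ with finitely many controls. For each polytope $\mathcal Y_i$ of $\mathcal Y$, the minimax theorem gives
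\[
\min_{Y\in\mathcal Y_i}\max_{a\in\mathcal A}\tr(a(X-Y))=\max_{a\in\mathcal A}\{\tr(aX)-\sigma_i(a)\},\qquad\sigma_i(a)=\max_{Y\in\mathcal Y_i}\tr(aY).
\]
The function $\sigma_i$ is affine on each cell of a finite polyhedral subdivision of $\mathcal A$. The last maximum may therefore be taken over the vertices of that subdivision.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:cartan}}

As in \cite{NTV}, we compare ordered eigenvalues by means of Weyl's inequality.

\subsection{The eigenvalues}
Conjugation by an orthogonal $3\times3$ matrix preserves $|x|$ and $P$. Every $x$ is conjugate to a diagonal matrix with entries
\[
x_k=r\sqrt{2/3}\,\cos(\psi+\pi/6+2\pi k/3),\qquad r=|x|,\quad|\psi|\le\pi/6 .
\]
We associate to $x$ the point $z=(r\cos\psi,r\sin\psi)$, which lies in a convex sector of $\rr^2$. At a diagonal matrix, $P=-\frac13r^3\sin3\psi$ and $DP$ is diagonal. In particular $|DP|=|x|^2$.

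By symmetry, $H_\delta(x)$ preserves the plane of diagonal matrices and each of the three coordinate lines of off-diagonal matrices. On the lines its eigenvalues are $-\sqrt6\,x_k-\delta P/r^2$. On the plane, in the polar frame, it equals
\[
r\begin{pmatrix}-\frac13(3-\delta)(2-\delta)\sin3\psi&-(2-\delta)\cos3\psi\\[2pt]-(2-\delta)\cos3\psi&\frac13(6+\delta)\sin3\psi\end{pmatrix}.
\]
Set $A=(12-4\delta+\delta^2)/6$, $B=2-\delta$, and
\[
T=r\sin3\psi,\qquad R=r\rho(\psi),\qquad\rho=(A^2\sin^23\psi+B^2\cos^23\psi)^{1/2}.
\]
The five eigenvalues are then
\[
\mu_0=-2z_2+\tfrac\delta3T,\qquad\mu_\pm=\pm\sqrt3\,z_1+z_2+\tfrac\delta3T,\qquad\nu_\pm=\tfrac{\delta(6-\delta)}6T\pm R .
\]
In the sector we have $\mu_-\le\mu_0\le\mu_+$. Since $2|\sin\psi|\le|\sin3\psi|$, we also have
\[
\big|2z_2+\tfrac{\delta(4-\delta)}6T\big|\le\big(1+\tfrac{\delta(4-\delta)}6\big)|T|\le A|T|\le R,
\]
which says that $\nu_-\le\mu_0\le\nu_+$. So $\mu_0$ is the middle eigenvalue. The sums of the two largest and of the two smallest eigenvalues are
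\[
g_\pm=z_2+\kappa T\pm(\sqrt3\,z_1+R),\qquad\kappa=\delta(8-\delta)/6\in[0,7/6].
\]

\subsection{Derivative bounds}
Subscripts on $T$ and $R$ denote derivatives in $z$. With $s=\sin\psi\in[-\frac12,\frac12]$,
\[
T_1=\sin3\psi\cos\psi-3\cos3\psi\sin\psi=8s^3\cos\psi,\qquad T_2=3-12s^2+8s^4 .
\]
Since $6|T_1|=24s^2|\sin2\psi|\le21s^2$, we obtain
\begin{equation}\label{eq:T}
|T_1|\le\tfrac{\sqrt3}2,\qquad\tfrac12\le T_2\le3,\qquad6|T_1|+T_2\le\tfrac{23}4 .
\end{equation}

Next, $R_1=\rho\cos\psi-\rho'\sin\psi$ and $R_2=\rho\sin\psi+\rho'\cos\psi$, where $\rho'=3(A^2-B^2)\sin3\psi\cos3\psi/\rho$. For $\delta\in[0,1]$ we have
\[
\rho\le A\le2,\qquad0\le A-B\le\tfrac12,\qquad B^2\ge\tfrac23A .
\]
The Cauchy--Schwarz inequality gives $\rho\ge(A+B)|\sin3\psi\cos3\psi|$, so $|\rho'|\le3(A-B)\le\frac32$. For $\psi\ge0$, the inequality $T_1\ge0$ gives $\rho'\sin\psi\le(A^2-B^2)\sin^23\psi\cos\psi/\rho$, and hence $R_1\ge B^2\cos\psi/\rho$. As $R_1$ is even in $\psi$, we conclude that
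\begin{equation}\label{eq:R}
R_1\ge\tfrac{\sqrt3}3,\qquad|R_2|\le\tfrac52 .
\end{equation}

We claim that in each direction $e=(e_1,e_2)$ one of the functions $\mu_0$, $\frac12(g_++g_-)$, $g_+$, $g_-$ increases at a definite rate throughout the sector. We use \eqref{eq:T} and \eqref{eq:R}.
\begin{enumerate}
\item If $e_2\le-\frac16|e_1|$, then $\partial_e\mu_0\ge|e_2|\big(2-\frac13(6|T_1|+T_2)\big)\ge\frac1{12}|e_2|$.
\item If $e_2\ge\frac23|e_1|$, then $\frac12\partial_e(g_++g_-)\ge e_2\big(1+\frac\kappa2-\frac{3\sqrt3}4\kappa\big)\ge\frac1{20}e_2$.
\item If $-\frac16|e_1|\le e_2\le\frac23|e_1|$, let $\pm$ be the sign of $e_1$. Then
\[
\partial_eg_\pm=|e_1|(\sqrt3+R_1\pm\kappa T_1)+e_2(1+\kappa T_2\pm R_2).
\]
The first bracket is at least $\frac{3\sqrt3}4$ and the second lies in $[-\frac32,7]$. So $\partial_eg_\pm\ge\big(\frac{3\sqrt3}4-\frac76\big)|e_1|\ge\frac18|e_1|$.
\end{enumerate}

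\subsection{Conclusion}
Let $Z=H_\delta(x)-H_\delta(y)$, and let $z,z'$ be the points of the sector associated to $x,y$. By Weyl's inequality,
\[
\mu_0(z)-\mu_0(z')\le\lmax(Z),\qquad g_\pm(z)-g_\pm(z')\le2\lmax(Z).
\]
Integrating the claim along the segment from $z'$ to $z$ gives $\lmax(Z)\ge c|z-z'|$. Since $\tr H_\delta=\frac13\delta(9-\delta)T$, we have $|\tr Z|\le C|z-z'|\le C\lmax(Z)$. The smallest eigenvalue of $Z$ is at least $\tr Z-4\lmax(Z)$, so
\[
\|Z\|\le C\lmax(Z).
\]

It remains to prove that $\|Z\|\ge c|x-y|$. Define a linear map $\Pi:\Sym\to\rr^5$ by $\Pi(X)\cdot e=\tr(XD^2P(e))$. The eigenvalues for $\delta=0$ show that
\[
\tr D^2P=0,\qquad\tr\big(D^2P(x)^2\big)=14|x|^2,\qquad\|D^2P(x)\|\le2|x| .
\]
Differentiating $|DP|^2=|x|^4$ gives $D^2P\,DP=2|x|^2x$, and homogeneity gives $D^2P\,x=2DP$. From \eqref{eq:H} we now find
\[
\Pi(H_\delta(x))=(14-4\delta)x+2\delta(\delta+2)\frac{P\,DP}{|x|^4}.
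\]
At a unit vector the derivative of $P\,DP/|x|^4$ is $DP\otimes(DP-4Px)+P\,D^2P$. Its norm is at most $(1-8P^2)^{1/2}+2|P|\le\sqrt{3/2}$. Therefore $|\Pi(Z)|\ge(10-6\sqrt{3/2})|x-y|\ge2|x-y|$, which completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ASS} S. N. Armstrong, L. Silvestre and C. K. Smart, \emph{Partial regularity of solutions of fully nonlinear, uniformly elliptic equations}, Comm. Pure Appl. Math. 65 (2012), 1169--1184.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{CaC} X. Cabr\'e and L. A. Caffarelli, \emph{Interior $C^{2,\alpha}$ regularity theory for a class of nonconvex fully nonlinear elliptic equations}, J. Math. Pures Appl. 82 (2003), 573--612.

\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, AMS Colloquium Publications 43, 1995.

\bibitem{CCKS} L. A. Caffarelli, M. G. Crandall, M. Kocan and A. \'Swi\c{e}ch, \emph{On viscosity solutions of fully nonlinear equations with measurable ingredients}, Comm. Pure Appl. Math. 49 (1996), 365--397.

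\bibitem{CS} L. A. Caffarelli and P. E. Souganidis, \emph{A rate of convergence for monotone finite difference approximations to fully nonlinear, uniformly elliptic PDEs}, Comm. Pure Appl. Math. 61 (2008), 1--17.

\bibitem{Chu} B. Chu, \emph{On singular sets of fully nonlinear uniformly elliptic equations}, arXiv:2608.18217.

\bibitem{GH} C. E. Guti\'errez and Q. Huang, \emph{Partial $C^{2,\alpha}$ and $W^{2,VMO}$ regularity for nondifferentiable fully nonlinear elliptic equations and Isaacs equations}, arXiv:2611.00137.

\bibitem{NTV} N. Nadirashvili, V. Tkachev and S. Vl\u{a}du\c{t}, \emph{A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012), 1589--1597.

\bibitem{NV07} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

\bibitem{NV08} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Singular viscosity solutions to fully nonlinear elliptic equations}, J. Math. Pures Appl. 89 (2008), 107--113.

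\bibitem{Sav} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{Tr} N. S. Trudinger, \emph{On the twice differentiability of viscosity solutions of nonlinear elliptic equations}, Bull. Austral. Math. Soc. 39 (1989), 443--447.

\bibitem{Tur} O. Turanova, \emph{Error estimates for approximations of nonlinear uniformly parabolic equations}, NoDEA Nonlinear Differential Equations Appl. 22 (2015), 345--389.

\end{thebibliography}

\end{document}
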